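\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{exa}{Example}[section]
\newcommand{\hk}{\mathbin{\lrcorner}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
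\newcommand{\ra}{\rangle}

\begin{document}

\title[A finiteness theorem for holonomy with skew torsion]{A finiteness theorem for the holonomy of connections with skew-symmetric torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C29; Secondary 53C05, 15A69}

\begin{abstract}
We study metric connections whose torsion is an arbitrary $3$-form. If the manifold is compact and the holonomy algebra acts irreducibly, the dimension of the manifold is bounded in terms of the dimension of that algebra. Thus a given compact connected Lie group is a holonomy group in only finitely many irreducible representations, as in Berger's theorem. No condition is imposed on the derivatives of the torsion. Without compactness the statement is false; in that case we obtain a normal form of the torsion for all but finitely many representations.
\end{abstract}

\maketitle
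\tableofcontents

\section{Introduction}\noindent
The irreducible holonomy representations of the Levi-Civita connection were listed by M.~Berger \cite{Be}. Apart from the isotropy representations of symmetric spaces, all of them are transitive on the unit sphere. In particular, a given compact group occurs in only finitely many irreducible representations. No such restriction survives if arbitrary torsion is allowed (see \cite{HO}). Between these extremes lie the metric connections whose torsion $T$ is a $3$-form, that is, those having the Riemannian geodesics. Already the flat ones are interesting: by a theorem of Cartan and Schouten, they live on products of Lie groups and $7$-spheres (see \cite{AF2}).

Agricola and Friedrich \cite{AF1} pointed out the lack of a general holonomy theory for these connections, and investigated constant torsion on euclidean space. That case was completed by Nagy \cite{Nagy} and by Olmos and Reggiani \cite{OR}. Reggiani \cite{Re} derived a theorem of Berger type for the group generated by the torsion, which differs from the holonomy group. For \emph{parallel} torsion, irreducible holonomy was classified by Cleyton and Swann \cite{CS}; see \cite{CMS,MS,Ni} for further developments and \cite{St} for \emph{closed} torsion. To our knowledge, no irreducible representation has been excluded for general $T$. We prove that on compact manifolds almost all of them are excluded. Manifolds are assumed to be connected throughout.

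\begin{thm}\label{main}
For every $d$ there is a number $N(d)$ with the following property. Let $\nabla$ be a metric connection with skew-symmetric torsion on a compact Riemannian manifold $M^n$, and let its holonomy algebra $\h$ have dimension $d$.
\begin{enumerate}
\item If $\h$ acts irreducibly, then $n\le N(d)$.
\item If $\h$ is simple, it preserves a nonzero subspace of dimension at most $N(d)$.
\end{enumerate}
\end{thm}

\noindent
For example, the irreducible subgroup $\SO(3)\subset\SO(2\ell+1)$ does not occur on a compact manifold once $\ell$ is large. The theorem applies to the Bismut connection of every compact Hermitian manifold. Compactness cannot be dropped (Example \ref{local}), and isotropy irreducible spaces show that no bound can be better than quadratic (Example \ref{wolf}). We do not compute $N(d)$, and we do not determine which of the finitely many remaining representations occur.

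\smallskip\noindent
The idea is that the curvature operator has rank at most $d$. If the representation is large, the connection is therefore flat up to tensors of bounded rank. Section~2 contains the curvature identities we need, and Section~3 sets up a calculus modulo such tensors. It uses Naslund's partition rank \cite{Nas} and the principle, familiar from \cite{AH,ESS}, that forms of high rank behave like independent variables.

\smallskip\noindent
In Sections 4 and 5 we eliminate the two Cartan--Schouten geometries in turn. First we show that $T$ satisfies the Jacobi identity up to bounded rank, which rules out large products of $7$-spheres. Then we replace $T$ by the Cartan form of a true compact Lie algebra and bound the dimension of this algebra. Hence $T$ itself has bounded rank.

\smallskip\noindent
In Section 6 we return to exact equations. Up to a form in boundedly many variables, $T$ is the alternation of an $\h$-valued Killing $1$-form (Theorem \ref{structure}). Compactness enters only in Section~7, where we study the growth of this $1$-form along geodesics.

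\section{Curvature identities and examples}\noindent
Write $V$ for a tangent space. We identify vectors with $1$-forms, and skew-symmetric endomorphisms with $2$-forms by $s(x,y)=\la sx,y\ra$. They act on forms by $s\cdot\varphi=\sum(e_i\hk s)\wedge(e_i\hk\varphi)$. For a $3$-form $T$, let $T_x=x\hk T$ and $T(x,y)=T_xy$, and put
\[
\delta\varphi=\sum_i T_{e_i}\wedge(e_i\hk\varphi),\qquad \sigma=\sigma(T)=\tfrac12\,\delta T .
\]
The operator $\delta$ is an antiderivation, and $\sigma$ is the Jacobiator of $T$. With $\mathfrak S$ denoting a cyclic sum,
\begin{equation}\label{alg}
\sigma(x,y,z,u)=\mathfrak S_{xyz}\la T(T(x,y),z),u\ra,\quad x\hk\sigma=-T_x\cdot T,\quad \delta s=s\cdot T,\quad \delta\sigma=0 .
\end{equation}
The last formula follows from $\delta\sigma=\sum T_{e_i}\wedge\delta T_{e_i}=-\delta\sigma$. These identities hold in any signature.

Now let $\nabla=\nabla^g+\frac12T$. The holonomy algebras form a parallel bundle $\h\subset\Lambda^2TM$. In a local orthonormal frame $\xi_1,\dots,\xi_d$ of $\h$, the curvature is $R(x,y)=F^a(x,y)\xi_a$. Repeated indices $a,b$ are summed. Derivatives of components are taken in a frame that is parallel at the point considered.

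\begin{prop}
The following identities hold:
\begin{align}
3\,dT&=2\sigma+2F^a\wedge\xi_a, \label{dT}\\
\nabla_xT&=-\tfrac12\,x\hk dT+(x\hk F^a)\wedge\xi_a
=\tfrac13\,T_x\cdot T+\tfrac23(x\hk F^a)\wedge\xi_a-\tfrac13(x\hk\xi_a)\wedge F^a, \label{nT}
\end{align}
\begin{multline}\label{ricci}
\xi_a(v,w)\big[\nabla_vF^a(w,u)+\nabla_wF^a(u,v)\big]-\xi_a(w,u)\nabla_vF^a(v,w)-\xi_a(u,v)\nabla_wF^a(v,w)\\
=\Big[F^a(v,w)\,\xi_a\cdot T+\tfrac12\,T(v,w)\hk dT-\big(T(v,w)\hk F^a\big)\wedge\xi_a\Big](u,v,w).
\end{multline}
\end{prop}

\begin{proof}
We have $dT=\sum e_i\wedge\nabla_{e_i}T+2\sigma$, and the first Bianchi identity reads
$\nabla_xT=x\hk(dT-\sigma)-F^a\wedge(x\hk\xi_a)$ (see \cite{FI}). Inserting the second formula into the first gives \eqref{dT}, and then \eqref{nT}. Next, insert the first expression in \eqref{nT} into the Ricci identity
$\nabla^2_{v,w}T-\nabla^2_{w,v}T=R(v,w)\cdot T-\nabla_{T(v,w)}T$ and evaluate on $(u,v,w)$. The derivatives of $dT$ drop out, leaving \eqref{ricci}.
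\end{proof}

\noindent
For $R=0$, formula \eqref{nT} says that $T$ is parallel for the connection with torsion $T/3$. This observation from \cite{AF2} is the model for Section 4.

\begin{exa}\label{wolf}
Let $H$ be a compact simple group of dimension $d>3$. The space $\SO(d)/\mathrm{Ad}\,H$ is isotropy irreducible (see \cite{Wo}). Its canonical connection has skew-symmetric torsion and holonomy algebra $\h$. Hence $N(d)\ge d(d-3)/2$. The normal homogeneous spaces $\SO(m)/H$, with $m$ arbitrarily large, show that $n$ is not bounded in part (2) of Theorem \ref{main}.
\end{exa}

\begin{exa}\label{local}
Let $\h\subset\mathfrak{so}(V)$ be irreducible, with $\dim V$ large in comparison to $\dim\h$. Choose generators $\zeta_1,\zeta_2$ of $\h$ and orthonormal vectors $p_1,p_2$ with $\zeta_i(p_1,p_2)=0$. Let $\pi$ be the projection onto $\{p_1,p_2\}^\perp$. The vector fields
\[
X_v(x)=v-\sum_i\zeta_i\big(\pi x,\,v-\tfrac12\pi v\big)\,p_i \qquad (v\in V)
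\]
satisfy $[X_v,X_w]=-\sum\zeta_i(v,w)p_i$. Near the origin, declare $v\mapsto X_v$ isometric, and let $\nabla^0$ make all $X_v$ parallel. If $\alpha^i$ is dual to the constant field $p_i$, then $\nabla^0+\sum\alpha^i\otimes\zeta_i$ has torsion $\sum\alpha^i\wedge\zeta_i$. At the origin, $R(v,w)=\sum\zeta_i(v,w)\zeta_i$ for $v,w\in\pi V$. The restrictions of $\zeta_1,\zeta_2$ to $\pi V$ are independent by Lemma \ref{hfree} below, so the holonomy algebra is $\h$. Thus every sufficiently large irreducible representation occurs on a noncompact manifold.
\end{exa}

\section{Tensors of bounded rank}\noindent
From now on we consider a sequence $(M_k,g_k,\nabla_k)$ of connections with skew-symmetric torsion, subject to the following hypothesis:
\begin{itemize}
\item[(H)] \emph{The holonomy algebras are isomorphic to a fixed Lie algebra $\h$. It acts faithfully on every irreducible summand of the tangent space, and the least dimension of such a summand tends to infinity.}
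\end{itemize}
There are finitely many compact Lie algebras of dimension $d$. So if either part of Theorem \ref{main} fails, there is a sequence of compact manifolds satisfying (H). Note that under (H) no nonzero ideal of $\h$ annihilates a nonzero vector.

We suppress the index $k$; \emph{bounded} means bounded independently of $k$. We work on nonempty open sets $\cU\subset M$, and allow ourselves to shrink $\cU$ and to pass to a subsequence a bounded number of times. A smooth map into a finite union of locally closed submanifolds sends some open set into one of them. By semialgebraic stratification and choice, we may therefore assume that the ranks occurring below are constant on $\cU$, and that pointwise algebraic choices are smooth.

\begin{dfn}
A tensor field $\Phi(x_1,\dots,x_p)$ is \emph{negligible}, written $\Phi\approx0$, if at each point of $\cU$ it is a sum of a bounded number of products $\Phi'(x_J)\Phi''(x_{J^c})$, where the $J$ are nonempty proper subsets of $\{1,\dots,p\}$. The \emph{support} of a form $\varphi$ is the smallest subspace $\Sigma$ with $\varphi\in\Lambda\Sigma$. A form is \emph{small} if its support has bounded dimension.
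\end{dfn}

\noindent
A $2$-form is negligible exactly if it is small, and an endomorphism is negligible exactly if it has bounded rank. We use three rules.
\begin{itemize}
\item[(R1)] A negligible tensor remains negligible if an argument is replaced by a vector-valued multilinear function of one or more new arguments.
\item[(R2)] A negligible tensor of order at least three remains negligible if one argument is fixed in a suitable subspace of bounded codimension, namely the common kernel of the linear factors in that argument. If there are no such factors, the argument may be fixed arbitrarily.
\item[(R3)] If $\Phi\approx0$, then $\nabla\Phi\approx0$, and $\nabla_Y\Phi\approx0$ for every vector field $Y$. This is the Leibniz rule, applied to smooth factors.
\end{itemize}

A bounded number of $2$-forms is called \emph{free} if the least rank of a nontrivial linear combination tends to infinity. Restriction to a subspace of bounded codimension preserves freeness. Given boundedly many further $2$-forms, we can enlarge a free family, one form at a time, until it spans them modulo small forms.

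\begin{lem}\label{free}
Let $s_1,\dots,s_m$ be free, and let $\varphi_1,\dots,\varphi_m$ be forms of degree $p\le3$.
\begin{enumerate}
\item Let $\Sigma$ have bounded dimension. For generic $x\perp\Sigma$, the vectors $s_jx$ are independent modulo $\Sigma$. Hence the numbers $s_j(x,y)$ can be prescribed by a choice of $y\perp\Sigma$.
\item If $\sum s_j\wedge\varphi_j$ is small, then $\varphi_j=\sum_l\beta_{jl}\wedge s_l$ with $\beta_{jl}=-\beta_{lj}$. If the $\varphi_j$ are small as well, they vanish.
\item Suppose that $\sum s_j\wedge\varphi_j=\chi_0+\sum r_i\wedge\chi_i$ with boundedly many $2$-forms $r_i$ and small forms $\chi_i$. Then $\varphi_j=\sum_l\beta_{jl}\wedge s_l$ modulo small forms, with $\beta_{jl}=-\beta_{lj}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is a theorem of Bre\v sar and \v Semrl \cite{BS}, valid over $\C$ as well. Compress the $s_j$ to $\Sigma^\perp$, and let $x$ maximize the dimension of the span of the $s_jx$. If a combination $s$ kills $x$, replacing $x$ by $x+\eps y$ shows that $sy$ lies in this span for all $y$. So $s$ has rank less than $m$, and the combination is trivial.

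(2) Let $\Sigma$ be the support of the sum. By (1), we can choose successively pairs $x_{ji},y_{ji}\perp\Sigma$, $1\le i\le4$, with $s_l(x_{ji},y_{ji})=\delta_{lj}$, different pairs being orthogonal for all $s_l$. Let $f_\eps$ be the identity on their span and multiplication by $\eps$ on its orthogonal complement. As $\eps\to0$, the forms $f_\eps^*s_j$ tend to symplectic forms in disjoint groups of eight variables, none of which belongs to $\Sigma$. Multiplication by such a form is injective in degrees at most three. By the K\"unneth formula, the Koszul complex
\[
\Lambda^2\R^m\otimes\Lambda^{p-2}V\longrightarrow\R^m\otimes\Lambda^pV\longrightarrow\Lambda^{p+2}V/\Lambda^{p+2}\Sigma
\]
of the limit forms is exact. Exactness is an open condition on complexes, and $f^*_\eps$ preserves $\Lambda\Sigma$. This proves the first claim. For the second, apply the first to the forms $\beta_{jl}$, which have degree at most one.

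(3) Enlarge the family so that it spans the $r_i$ modulo small forms, and apply (2). The coefficients of the new members are small. By the second claim of (2), all $\beta_{jl}$ involving a new member vanish.
\end{proof}

\noindent
We call vectors as in (1) \emph{far} if $\Sigma$ contains all the vectors and small supports under consideration, together with their images under $\h$.

\begin{lem}\label{maxrank}
Let $W\subset V$ have bounded codimension, and choose $q\in W$ with $T_q$ of maximal rank. Put $I=\im T_q$ and $K=\ker T_q$. Then $V=I\oplus K$ and $T(K,K)\subset W^\perp$. In particular, $\sigma(\,\cdot\,,K,K,K)\approx0$, and $(s\cdot T)(K,K,K)\approx0$ for every $2$-form $s$.
\end{lem}

\begin{proof}
For $w\in W$, the rank of $T_q+\eps T_w$ does not exceed that of $T_q$. This forces $T_wK\subset I=K^\perp$. Now expand the vectors of $T(K,K)$ in a basis of $W^\perp$.
\end{proof}

\noindent
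By (H), the highest weights of $V$ are unbounded. We fix a simple ideal $\h_1\subset\h$ whose highest root vector $e_\theta$ satisfies $e_\theta^2\ne0$ on $V\otimes\C$.

\begin{lem}\label{hfree}
The forms $\xi_1,\dots,\xi_d$ are free, even over $\C$. If $\xi,\zeta\in\h$ are nonzero and $\xi\zeta+\zeta\xi\approx0$, then neither has a component in $\h_1$.
\end{lem}

\begin{proof}
The conjugates of an element of $\h\otimes\C$ span a space of dimension at most $d$, and the sum of their images is an invariant subspace. So an element of bounded rank is zero. In the same way, $\xi\zeta+\zeta\xi=0$. Thus the symmetric product of $\xi$ and $\zeta$ lies in the kernel of $S^2\h\to\mathrm{End}\,V$, which is a submodule.

Suppose that both $\h_1$-components are nonzero. Their product does not vanish identically on the orbit of $e_\theta$, since this orbit is irreducible and spans $\h_1\otimes\C$. Hence it has a nonzero component in the module of highest weight $2\theta$, which occurs once in $S^2\h\otimes\C$. Then $e_\theta^2=0$, a contradiction. If only $\xi$ has an $\h_1$-component, the kernel contains $\h_1\cdot\zeta$. Then $\h_1$ annihilates $\zeta V$, and $\zeta=0$.
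\end{proof}

\begin{prop}\label{analytic}
For large $k$, the metric and the connection are real analytic. If a class of local sections of $\h$ contains all $R(Y,Z)$, and is stable under covariant derivatives and under bounded linear combinations with smooth coefficients, then it contains a frame of $\h$.
\end{prop}

\begin{proof}
In holonomy frames, the second Bianchi identity and \eqref{ricci} are linear equations for $\nabla R$ with constant coefficients. By \eqref{dT}, their right hand sides are polynomials in $T$ and $R$. Let $\lambda\otimes F^a\otimes\xi_a$, with $\lambda\neq0$, be a complex solution of the homogeneous equations. The Bianchi identity gives $F^a=\lambda\wedge\gamma^a$. Taking $\lambda(v)=1$ and $u,w\in\ker\lambda$ in \eqref{ricci} gives $\gamma^a(w)\xi_a(w,u)=0$. By Lemmas \ref{free}(1) and \ref{hfree}, $F^a=0$.

A system without complex characteristics is of finite type (see \cite{Sp}). Hence some $\nabla^rR$ is a polynomial in $T,R,\dots,\nabla^{r-1}R$. Together with \eqref{nT}, this yields a polynomial system of ordinary differential equations for these tensors along geodesics. By the structure equations, the radially parallel coframe and its connection forms are then analytic in normal coordinates. The transition maps between normal charts are analytic, too.

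Consequently, the curvature and its derivatives span $\h$ at every point (see \cite[II.10, III.9]{KN}). On $\cU$ the spans of the derivatives up to a given order have constant rank, so they stabilize after at most $d$ steps. This gives the second claim.
\end{proof}

\section{The Jacobi identity for the torsion form}\noindent
For an endomorphism $s$, let $s^{(i)}\Phi$ be the tensor obtained from $\Phi$ by replacing $x_i$ with $sx_i$. Define tensors in five variables by
\[
P_{ij}=\sgn(ijlmr)\,\sigma\big(T(x_i,x_j),x_l,x_m,x_r\big),\qquad \psi_i=\tfrac13\sum_{j\ne i}P_{ij},
\]
where $\{i,j,l,m,r\}=\{1,\dots,5\}$. Then $P_{ij}=P_{ji}$, and $\delta\sigma=0$ means $\sum\psi_i=0$.

We say that a tensor of order five has \emph{type $(2,3)$} if it is a bounded sum of products of a bilinear and a trilinear form. Expressions with repeated arguments stand for their polarizations. By \eqref{dT} and \eqref{ricci},
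\begin{equation}\label{binary}
\Xi(u,v,w):=\sigma\big(u,v,w,T(v,w)\big)\quad\text{has type }(2,3),
\end{equation}
with smooth factors. Polarization shows that $P_{13}-P_{14}-P_{23}+P_{24}$ and its permutations have type $(2,3)$. Solving this linear system, we obtain
\begin{equation}\label{five}
P_{ij}\approx\psi_i+\psi_j .
\end{equation}
By (R2), this remains true if one argument is fixed arbitrarily.

\begin{dfn}
For a $2$-form $s$, put $\eta=s\cdot T$ and define tensors in four variables by
$E_{ij}=\sgn(ijlm)\la T(x_i,x_j),\eta(x_l,x_m)\ra$. We call $s$ \emph{tame} if
\begin{equation}\label{tame}
E_{ij}\approx\Big(s^{(i)}+s^{(j)}-\tfrac23\sum_{l=1}^4s^{(l)}\Big)\sigma .
\end{equation}
Let $\fa$ be the class of endomorphism fields $X$ with $X^{(1)}\sigma\approx0$.
\end{dfn}

\noindent
The class $\fa$ is a right ideal. Every $T_y$ is tame, whether $y$ is fixed or regarded as a further variable. Indeed, apply \eqref{five} to $x_0=y,x_1,\dots,x_4$. Then $P_{0i}=T_y^{(i)}\sigma$ and $P_{ij}=E_{ij}$, and \eqref{tame} is the relation $P_{ij}\approx P_{0i}+P_{0j}-2\psi_0$.

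Let $s$ be tame, and let $Q_{ij}$ be defined like $P_{ij}$, with $sT(x_i,x_j)$ in place of $T(x_i,x_j)$. We evaluate both sides of
\[
\sigma\big(x_1,x_2,x_3,\eta(x_4,x_5)\big)=\mathfrak S_{123}\big\la T(T(x_1,x_2),x_3),\eta(x_4,x_5)\big\ra .
\]
The left side equals $-Q_{45}+(s^{(4)}+s^{(5)})P_{45}$. By \eqref{tame}, the right side is, up to a negligible tensor,
$\frac13\mathfrak S_{123}\big(Q_{12}+(s^{(3)}-2s^{(4)}-2s^{(5)})P_{12}\big)$. Since $\mathfrak S_{123}P_{12}\approx-2P_{45}$, we get
\begin{equation}\label{comp}
3Q_{45}+(s^{(4)}+s^{(5)})P_{45}+\mathfrak S_{123}\big(Q_{12}+s^{(3)}P_{12}\big)\approx0 .
\end{equation}
The same holds for any other pair in place of $\{4,5\}$.

\begin{lem}\label{ideal}
If $X\in\fa$ and $s$ is tame, then $sX\in\fa$. Moreover, $[\h,\fa]\subset\fa$.
\end{lem}

\begin{proof}
Evaluate all tensors on $(Xx_1,x_2,\dots,x_5)$. For $i,j\ne1$, the tensors $P_{ij}$ and $Q_{ij}$ become negligible. By \eqref{five} and $\sum\psi_i=0$, so do all $\psi_i$, and hence all $s^{(l)}\psi_i$ with $l\neq1$. Put $y_i=s^{(1)}\psi_i$. Formula \eqref{comp} for the pairs $\{1,j\}$ and $\{4,5\}$ gives
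\[
3Q_{1j}+y_1+y_j\approx0,\qquad Q_{12}+Q_{13}+y_2+y_3\approx0 .
\]
Thus $y_i+y_j\approx y_1$ for distinct $i,j\neq1$. As $\sum y_i=0$, all $y_i$ are negligible. In particular, $\sigma(T(x_2,x_3),sXx_1,x_4,x_5)\approx0$.

Fix $x_2=q$ according to (R2) and Lemma \ref{maxrank}. Then $\sigma(sX\,\cdot\,,I,\,\cdot\,,\,\cdot\,)\approx0$. Split the last three arguments along $I\oplus K$. The only remaining term is $\sigma(sX\,\cdot\,,K,K,K)\approx0$. Hence $sX\in\fa$.

By \eqref{nT}, $\nabla_Y\sigma\approx\frac13T_Y\cdot\sigma$. Since $T_YX\in\fa$, it follows that $X^{(1)}\nabla_Y\sigma\approx0$, and (R3) gives $\nabla_YX\in\fa$. Now apply Proposition \ref{analytic} to the sections $\zeta$ with $[\zeta,\fa]\subset\fa$.
\end{proof}

\begin{lem}\label{exists}
There is a nowhere vanishing tame section of $\h$ over $\cU$.
\end{lem}

\begin{proof}
The tensor $\Xi$ is an equivariant cubic polynomial in $T$. Fix a vector $x$. By \eqref{binary}, both $\nabla_x\Xi$ and $T_x\cdot\Xi$ have type $(2,3)$. By \eqref{nT}, so does the variation of $\Xi$ in the direction
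\[
\dot T=\tfrac23(x\hk F^a)\wedge\xi_a-\tfrac13(x\hk\xi_a)\wedge F^a .
\]
For a single summand $\dot T=\alpha\wedge s$ we have $\dot\sigma=T_\alpha\wedge s-\alpha\wedge(s\cdot T)$ and $\dot T(v,w)=\alpha(v)sw-\alpha(w)sv+s(v,w)\alpha$. Modulo type $(2,3)$ and multiples of $\alpha(u)$ and $\alpha(w)$, this yields
\[
\dot\Xi=\alpha(v)L_s(u,v,w),\qquad L_s(u,v,w)=(s\cdot T)\big(u,w,T(v,w)\big)+\sigma(u,v,w,sw).
\]
Add up the summands, polarize in $v$, and fix one of the two resulting arguments to be $y$. We find that $L_s\approx0$ for $s=\frac23F^a(x,y)\xi_a-\frac13\xi_a(x,y)F^a$.

The polarized form of $L_s\approx0$ is $E_{23}-E_{24}\approx(s^{(3)}-s^{(4)})\sigma$. So $E_{ij}-(s^{(i)}+s^{(j)})\sigma$ is independent of the pair $\{i,j\}$, up to negligible tensors. Since $\sum_{i<j}E_{ij}=s\cdot\sigma=-\sum s^{(l)}\sigma$, the form $s$ is tame.

Thus the image of the operator $B=2R-R^t$ on $\Lambda^2V$, which has dimension at most $2d$, consists of tame forms. We may assume $R\neq0$ on $\cU$. If $R$ does not vanish on $\h^\perp$, use that $B=2R$ there. Otherwise $B$ takes values in $\h$, and $B\ne0$ because $3R=2B+B^t$.
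\end{proof}

\begin{lem}\label{ina}
Every tame section $\xi$ of $\h$ belongs to $\fa$.
\end{lem}

\begin{proof}
Let $\Delta(T,s)$ be the difference of the two sides of \eqref{tame}. Differentiate $\Delta(T,\xi)\approx0$ in a direction $x$, which we regard as a fifth variable. The term $\Delta(T,\nabla_x\xi)$ is negligible, because $\nabla_x\xi\in\h$ depends on only $d$ linear forms in $x$. The curvature terms of \eqref{nT} contribute a negligible tensor by (R1). By equivariance, the variation $T_x\cdot T$ contributes $T_x\cdot\Delta(T,\xi)-\Delta(T,[T_x,\xi])$. Hence $\Delta(T,[T_x,\xi])\approx0$. Therefore \eqref{tame} holds, with $x$ as a variable, for
\[
D_x=[T_x,\xi]-T_{\xi x}=-x\hk(\xi\cdot T)-2T_{\xi x}.
\]
On the other hand, \eqref{tame} for $\xi$ gives
\[
(D_{x_1}\cdot T)(x_2,x_3,x_4)=E_{23}+E_{24}+E_{34}+2\xi^{(1)}\sigma\approx0 .
\]
So the left side of \eqref{tame} for $D_x$ is negligible, and we conclude that $D_x^{(i)}\sigma\approx0$ for each $i$. Split $D_xy=T(x,\xi y)-T(\xi x,y)-\xi T(x,y)$ into its symmetric and skew-symmetric parts in $x,y$. With $s=\xi$, we obtain
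\begin{equation}\label{PQ}
(\xi^{(i)}-\xi^{(j)})P_{ij}\approx0,\qquad Q_{ij}\approx0 .
\end{equation}

Put $y_{ij}=\xi^{(i)}\psi_j$ and $\tau=\sum y_{ii}$, so that $\sum_jy_{ij}=0$. The first relation in \eqref{PQ} reads $y_{ij}-y_{jj}\approx y_{ji}-y_{ii}$. Summing over $j$ gives $c_i:=\sum_jy_{ji}\approx5y_{ii}-\tau$. Formula \eqref{comp} becomes
\[
3(y_{ii}+y_{jj})+2(y_{ij}+y_{ji})\approx\tau+c_i+c_j .
\]
Together, these relations yield $(\xi^{(i)}-\xi^{(j)})\psi_j\approx-\tau/4$ for $i\ne j$. Consequently $\xi^{(i)}-\xi^{(l)}$ annihilates $\psi_j$ for $j\ne i,l$, and therefore also $\tau$, modulo negligible tensors. It follows that
\begin{equation}\label{diff}
(\xi^{(3)}-\xi^{(4)})P_{12}\approx0,\qquad(\xi^{(2)}-\xi^{(3)})(\xi^{(2)}-\xi^{(4)})P_{12}\approx0 .
\end{equation}

Fix $x_1=q$ in \eqref{PQ} and \eqref{diff}, according to (R2) and Lemma \ref{maxrank}. From $Q_{12}\approx0$ we get $\sigma(\xi I,\,\cdot\,,\,\cdot\,,\,\cdot\,)\approx0$. Taking $x_3\in I$ in \eqref{diff} then gives
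\begin{equation}\label{twoI}
\sigma(I,I,\xi\,\cdot\,,\,\cdot\,)\approx0,\qquad\sigma(T_q\xi^2\,\cdot\,,I,\,\cdot\,,\,\cdot\,)\approx0 .
\end{equation}
Next, take $x_1=q$ and $x_4,x_5\in K$ in \eqref{five}. Then $P_{14}=P_{15}=0$ and $P_{45}\approx0$. Hence $\psi_1\approx0$, which means
$\sigma(T_qx_2,x_3,K,K)\approx\sigma(T_qx_3,x_2,K,K)$. With \eqref{twoI}, this shows $\sigma(I,\xi^2\,\cdot\,,K,K)\approx0$.

Thus $\sigma(\xi^2\,\cdot\,,\,\cdot\,,\,\cdot\,,\,\cdot\,)$ is negligible whether at least two, exactly one, or none of its last three arguments lie in $I$, the others lying in $K$. So $\xi^2\in\fa$. Since $\xi$ and $\xi^2$ have the same image, $\xi\in\fa$.
\end{proof}

\begin{prop}\label{jacobi}
We have $\sigma\approx0$, and $\xi\cdot T\approx0$ for all $\xi\in\h$.
\end{prop}

\begin{proof}
By the last three lemmas, $\fa$ contains a frame $\zeta_i$ of a nonzero ideal of $\h$. It then contains the invertible endomorphism $\sum\zeta_i^2$, so $\sigma\approx0$.

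Let $Y$ be any vector field and $\eta=T_Y\cdot T$. By \eqref{tame}, $\la T(x_1,x_2),\eta(x_3,x_4)\ra\approx0$. Fixing $x_1=q$ gives $\eta(I,\,\cdot\,,\,\cdot\,)\approx0$, and Lemma \ref{maxrank} gives $\eta\approx0$. Hence $\nabla_YT\approx0$ by \eqref{nT}. Now Proposition \ref{analytic} applies to the sections $\xi$ with $\xi\cdot T\approx0$.
\end{proof}

\section{$3$-forms with negligible Jacobiator}\noindent
This section is algebraic: we consider one tangent space of each $M_k$. For a compact semisimple Lie algebra $\g$ with an invariant inner product, let $T^\g(x,y,z)=\la[x,y],z\ra$.

\begin{prop}\label{stab}
Suppose that $\sigma(T)\approx0$. Then there are a compact semisimple Lie algebra $\g$, possibly zero, and a linear map $f:V\to\g$ such that $T\approx f^*T^\g$ and $ff^t\approx\mathrm{id}$.
\end{prop}

\begin{proof}
\emph{Step 1.} Restricting $T$ to a subspace $V'$ replaces $\sigma$ by the restriction of $\sigma-\frac12\sum T_e\wedge T_e$, where $e$ runs through an orthonormal basis of $V'^\perp$. So we can pass to a subspace $V'$ of bounded codimension, on which the linear factors of $\sigma$ vanish, and obtain
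\[
\sigma(T|_{V'})=\tfrac12\sum_{j=1}^m\eps_j\,s_j\wedge s_j,\qquad\eps_j=\pm1,
\]
with $m$ bounded. Among all subsequences, subspaces and such expressions, choose one with the least number of positive signs.

Equip $\R^m$ with the form $\sum\eps_jc_j^2$, and consider the subspace of all $c$ for which $\sum c_js_j$ is small. This subspace is negative definite. Indeed, if it contained a vector $c\neq0$ of nonnegative square, we could restrict further so as to kill $\sum c_js_j$. This would remove a positive square and add only negative ones. Splitting off this subspace, we may assume that
\[
\sigma(T|_{V'})=\tfrac12\sum\eps_j\,s_j\wedge s_j+\sigma_0,\qquad s_j\text{ free},\quad\sigma_0\text{ small}.
\]

\emph{Step 2.} Let $\hat V=V'\oplus\R^m$, with new orthogonal variables $z_j$ of square $-\eps_j$. Put
\[
\hat T=T|_{V'}+\sum z_j\wedge s_j+\tfrac12\sum z_j\wedge z_l\wedge\beta_{jl}+\tfrac16\sum c_{jlr}\,z_j\wedge z_l\wedge z_r ,
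\]
where the $1$-forms $\beta_{jl}$ and the numbers $c_{jlr}$ are skew-symmetric in their indices. Then
\[
\hat\sigma:=\sigma(\hat T)=\sigma_0+\sum z_j\wedge\varphi_j+\tfrac12\sum z_j\wedge z_l\wedge\varphi_{jl}+\cdots ,
\]
and the omitted terms are automatically small. We use the identity $\hat\delta\hat\sigma=0$ from \eqref{alg}.

Its part of degree zero in $z$ is $\sum\eps_js_j\wedge\varphi_j=\delta\sigma_0$. By Lemma \ref{free}(3), $\varphi_j=\sum_l\eps_l\beta'_{jl}\wedge s_l$ modulo small forms, with $\beta'$ skew-symmetric. A change of $\beta$ by $\dot\beta$ changes $\varphi_j$ by $\sum_l\eps_l\dot\beta_{jl}\wedge s_l$. So we can make all $\varphi_j$ small.

The part of degree one then shows that Lemma \ref{free}(3) applies to $\sum_j\eps_js_j\wedge\varphi_{jl}$. Hence $\varphi_{jl}=\sum_r\eps_rc'_{jlr}s_r$ modulo small forms, where $c'$ is skew-symmetric in $j,r$. By freeness it is skew-symmetric in $j,l$, too. A change of $c$ by $\dot c$ changes $\varphi_{jl}$ by $-\sum_r\eps_r\dot c_{jlr}s_r$ and does not affect $\varphi_j$. So we can make $\hat\sigma$ small.

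\emph{Step 3.} The kernel $\fn$ of $\hat\sigma$ has bounded codimension. For $x\in\fn$, the map $\hat T_x$ preserves $\hat T$ by \eqref{alg}, and hence preserves $\fn$. Thus $\fn$ is a Lie algebra with an invariant form of bounded index and nullity. As in \cite{MR}, take a maximal isotropic ideal $\fl$. It has bounded dimension, and the Cartan form descends to $\fl^\perp/\fl$. This quotient has no nonzero isotropic $\fn$-submodule, so it is an orthogonal sum of simple and abelian ideals.

The simple ideals on which the form is not positive definite have bounded total dimension, because the index of such a form tends to infinity with the dimension. Let $\g$ be the sum of the other simple ideals. A subspace of bounded codimension in $V'\cap\fl^\perp$ then embeds isometrically, with bounded codimension, into the sum of $\g$ and a euclidean abelian algebra. Define $f$ as the orthogonal projection onto this subspace, followed by the embedding and the projection to $\g$.
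\end{proof}

\begin{prop}\label{Tsmall}
Under hypothesis {\rm(H)}, the torsion is negligible.
\end{prop}

\begin{proof}
It suffices to show, for any sequence of points of $\cU$, that the algebra $\g$ of Proposition \ref{stab} has bounded dimension along a subsequence. We may discard ideals of bounded dimension. In a simple algebra of rank $r$, every nonzero $\ad y$ has rank at least $r$. Considering a generic element, we see that a subspace on which $\ad$ has bounded rank lies in an ideal of bounded dimension. In particular, given a subspace of bounded dimension, we may discard an ideal so that the forms $\delta\beta=\ad\beta$, for $\beta$ in a basis of its projection, are free. Here $\delta$ refers to $T^\g$, so that $\delta^2=0$.

For $\xi\in\h$, put $\xi'=f\xi f^t$. Evaluating $\xi\cdot T\approx0$ on $\ker f\times f^t\g\times f^t\g$ gives $T^\g(f\xi x,y,z)\approx0$ for $x\in\ker f$. By (R2) and the preceding remark, $f\xi$ has bounded rank on $\ker f$. Therefore
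\begin{equation}\label{transfer}
f\xi\approx\xi'f,\qquad[\xi',\zeta']\approx[\xi,\zeta]',\qquad\delta\xi'=\xi'\cdot T^\g\approx0 .
\end{equation}
Write $\delta\xi'=\sum\beta_i\wedge r_i$ with the $\delta\beta_i$ free. On the common kernel of the $\beta_i$ we have $\sum\delta\beta_i\wedge r_i=0$. By Lemma \ref{free}(2), $r_i=\sum c_{ij}\delta\beta_j$ modulo small forms, with $c$ skew-symmetric. Hence $\chi=\delta\big(\xi'+\frac12\sum c_{ij}\beta_i\wedge\beta_j\big)$ is small. Let $e$ run through an orthonormal basis of its support. We may assume the $\delta e$ free, and then $0=\delta\chi=\sum\delta e\wedge(e\hk\chi)$ implies $\chi=0$. By Whitehead's lemma, $\xi'\approx\ad\rho(\xi)$ for a linear map $\rho:\h\to\g$. After discarding one more ideal, $\rho$ is a homomorphism by \eqref{transfer}.

Fix a Casimir element of $[\h,\h]$. By (H), its least eigenvalue $c_k$ on $V$ tends to infinity. By \eqref{transfer}, its action on $\g$ through $\rho$ has only a \emph{bounded number of eigenvalues below $c_k$}, counted with multiplicity. Each simple ideal of $\g$ contains a trivial module or a simple ideal of $\h$. So the number of simple ideals is bounded.

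If $\dim\g\to\infty$, one of them is a classical algebra $\g_1$ whose standard module $E$ has unbounded dimension. If the highest weights of $[\h,\h]$ in $E$ are bounded, so are all Casimir eigenvalues on $\g_1$, a contradiction. Otherwise there is a highest root vector $e_\vartheta$ of a simple ideal of $\h$ such that, for every fixed $r$, eventually $e_\vartheta^r\neq0$ on $E$. For odd $r$, these powers lie in $\g_1\otimes\C$ and are highest weight vectors of weight $r\vartheta$. Their Casimir eigenvalues do not depend on $k$, so an unbounded number of them lies below $c_k$. This is again a contradiction.
\end{proof}

\section{The normal form of the torsion}\noindent
We now obtain exact formulas. A pair $(u,v)$ is called \emph{isotropic} if $\xi_a(u,v)=0$ for all $a$.

\begin{prop}\label{normal}
Under hypothesis {\rm(H)}, we have on $\cU$
\[
T=\alpha^a\wedge\xi_a+T_0,\qquad dT=G^{ab}\,\xi_a\wedge\xi_b+\omega^a\wedge\xi_a+\Omega_0 ,
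\]
with $G$ symmetric and $T_0,\omega^a,\Omega_0$ small. Put $A=\alpha^a\otimes\xi_a$ and $\omega=\omega^a\otimes\xi_a$, and let $\cA$ be the span of the $\alpha^a$. Then:
\begin{enumerate}
\item $\omega^a\in\Lambda^2\cA$. Where $\omega\ne0$, neither $A$ nor $\omega$ has a component in $\h_1$.
\item $(\nabla_xA)(x)=0$ and $\ \nabla_xT_0=-\frac12\big((x\hk\xi_a)\wedge\omega^a+x\hk\Omega_0\big)$.
\item The connection $\nabla^0=\nabla-A$ has torsion and curvature
\[
T^0(x,y)=T_0(x,y)+\xi_a(x,y)\,\alpha^a,\qquad R^0(x,y)=\xi_a(x,y)\,S^a-\tfrac12\,\omega(x,y),\qquad S^a\in\h .
\]
\end{enumerate}
\end{prop}

\begin{proof}
By Proposition \ref{Tsmall}, we can extend $s_1=\xi_1,\dots,s_d=\xi_d$ to a free family such that
\[
T=\sum_j\alpha^j\wedge s_j+T_0,\qquad F^a\approx\sum_jc^{aj}s_j ,
\]
with $T_0$ small. For the moment, let $A(x)=\sum_j\alpha^j(x)s_j\approx T_x$, and let $\cA$ be the span of all $\alpha^j$. For a fixed isotropic pair, write $\Omega_{uv}=dT(u,v,\,\cdot\,,\,\cdot\,)$. By \eqref{alg} and \eqref{dT},
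\begin{equation}\label{Omega}
\tfrac32\,\Omega_{uv}\approx W(u,v):=R(u,v)+A(T(u,v))-[A(u),A(v)] .
\end{equation}
If $\xi_a(v,w)=\xi_a(w,u)=F^a(v,w)=0$, then \eqref{ricci} reduces to $\la\Omega_{uv}T_vw,w\ra=0$. These $w$ form a subspace of bounded codimension, so
\begin{equation}\label{anti}
\Omega_{uv}A(v)+A(v)\Omega_{uv}\approx0 .
\end{equation}

Let $(u,y)$ be isotropic, with $y\perp\cA$ and $\h u\cap\cA=0$. We claim that $\Omega_{uy}\approx0$. Extend $y$ to a section of $\cA^\perp$ and differentiate $T_y\approx0$. This gives $y\hk\nabla_uT\approx-A(\nabla_uy)$, whereas \eqref{nT} gives
\[
y\hk\nabla_uT\approx\tfrac23R(u,y)-\tfrac13A(T(u,y)).
\]
With \eqref{Omega}, we obtain $\Omega_{uy}\approx A(z)$ for some $z$. As $\h u\cap\cA=0$, we can take $z\perp\h u$. Polarizing \eqref{anti} with the vectors $y$ and $z$ yields $A(z)^2\approx0$. Since $A(z)$ is skew-symmetric, the claim follows.

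In particular, $R(u,y)+A(T(u,y))=0$ by freeness. For $j>d$, choose far vectors $u,y$ with $s_l(u,y)=\delta_{lj}$. Then $T(u,y)=\alpha^j$, and we get $c^{aj}\xi_a+A(\alpha^j)=0$. The coefficient of $s_j$ is $|\alpha^j|^2$. Hence $\alpha^j=0$ and $c^{aj}=0$ for all $j>d$. This proves the formula for $T$. The formula for $dT$ follows from \eqref{dT} and $[\h,\h]\subset\h$.

For isotropic pairs we now have $\Omega_{uv}\approx\omega(u,v)$. By adding far vectors, any pair can be made isotropic, with $\h u\cap\cA=0$, without changing the values of the small forms involved. So the claim gives $\omega^a\in\Lambda^2\cA$, and \eqref{anti} shows that $\omega(u,v)$ and $A(v)$ anticommute up to bounded rank for all $u,v$. If $\omega\neq0$, both are nonzero for generic $u,v$, and Lemma \ref{hfree} yields (1). In the same way, \eqref{Omega} gives $W\equiv\frac32\omega$ modulo $\h\otimes\h$, because the components of $W$ lie in $\h$ up to small forms.

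Insert the formulas for $T$ and $dT$ into \eqref{nT}, and compare terms by Lemma \ref{free}(2). We get the formula for $\nabla_xT_0$ as well as
\[
(\nabla_xA)(y)=R(x,y)-G^{ab}\xi_b(x,y)\,\xi_a-\tfrac12\,\omega(x,y).
\]
This proves (2). Finally, modulo $\h\otimes\h$,
\[
R^0(x,y)=R(x,y)-2(\nabla_xA)(y)-A(T(x,y))+[A(x),A(y)]\equiv(\omega-W)(x,y)\equiv-\tfrac12\,\omega(x,y).
\]
The formula for $T^0$ is immediate.
\end{proof}

\noindent
By the Ricci identity, the Killing equation $(\nabla_xA)(x)=0$ expresses $\nabla^2A$ linearly through $A$ and $\nabla A$. Thus $(A,\nabla A)$ is a parallel section for an analytic connection. As in Nomizu's theorem \cite{No}, $A$ extends analytically to the universal cover of $M$. The Killing equation and the bound on the support of $T-\alpha^a\wedge\xi_a$ persist by analyticity. This bound determines $A$ uniquely, by Lemma \ref{free}(2). Hence \emph{$A$, $T_0$ and $\nabla^0$ are defined and analytic on all of $M$}. Since this holds along a subsequence of every sequence satisfying (H), we have proved the following result, in which $M$ need not be complete.

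\begin{thm}\label{structure}
For every $d$ there is a number $N$ with the following property. Let $\nabla$ be a metric connection with skew-symmetric torsion on $M^n$, $n>N$, whose holonomy algebra $\h$ has dimension $d$ and acts irreducibly. Then there is an $\h$-valued Killing $1$-form $\alpha^a\otimes\xi_a$ on $M$ such that, at each point, $T-\alpha^a\wedge\xi_a$ depends on at most $N$ variables. \qed
\end{thm}

\section{Holonomy on compact manifolds}\noindent
We finish the proof of Theorem \ref{main} by showing that no sequence of compact manifolds satisfies (H). Assume the contrary. After passing to finite covers, the simple ideals of $\h$ define parallel subbundles.

Fix $v$ with $v\hk\omega=0$, and choose far vectors $x,y$ with $\xi_b(x,y)=\delta_{ab}$. Evaluate the Bianchi identities
\begin{gather*}
\mathfrak S\,R^0(x,y)v=\mathfrak S\big[T^0(T^0(x,y),v)+(\nabla^0_vT^0)(x,y)\big],\\
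\mathfrak S\big[(\nabla^0_vR^0)(x,y)+R^0(T^0(x,y),v)\big]=0 .
\end{gather*}
By Proposition \ref{normal}, only the displayed summands survive. We obtain on $\cU$
\begin{equation}\label{ode}
\nabla^0_v\alpha^a=S^av+T_0(v,\alpha^a)+\xi_b(v,\alpha^a)\,\alpha^b,\qquad\nabla^0_vS^a=\xi_b(v,\alpha^a)\,S^b .
\end{equation}
If $\omega$ has no component in an ideal $\fj$, the $\fj$-component of the second equation holds for every $v$.

Call a geodesic \emph{admissible} if it starts in $\cU$ with velocity $v$ orthogonal to $\cA$ and to the support of $T_0$. By Proposition \ref{normal}(1) and (2), the conditions $A(v)=0$, $v\hk\omega=0$ and $v\hk T_0=0$ persist along it while it stays in $\cU$. The first one persists for all time, so $\nabla$ and $\nabla^0$ have the same parallel frames along it. We work in such a frame.

\begin{lem}
The connection $\nabla^0$ is flat, and $\omega=0$.
\end{lem}

\begin{proof}
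We may assume that $\omega$ vanishes either everywhere or nowhere on $\cU$. Put $\fj=\h$ in the first case and $\fj=\h_1$ in the second. Then $\omega$ has no $\fj$-component. The $\fj$-components $S^a_\fj$ are components of $R^0$, so they extend analytically to $M$. They satisfy the linear equation in \eqref{ode} in every direction. As $M$ is compact, $|S_\fj|$ is either identically zero or bounded away from zero.

Choose an admissible geodesic whose initial velocity $v$ is far, so that the vectors $\xi_av$ are independent modulo the initial space $\cA(0)$. By \eqref{ode}, the vectors $\beta^a(t)=\alpha^a(t)-tS^a(t)v$ satisfy $\dot\beta^a=\xi_b(v,\alpha^a)\beta^b$. Hence they remain in $\cA(0)$, and
\[
\alpha^a(t)-t\,S_\fj^a(t)\,v\ \in\ \cA(0)+\fj^\perp v .
\]
By analyticity, this holds for all $t\in\R$. Since $A$ is bounded on $M$, it follows that $S_\fj(t)\to0$. Therefore $S_\fj=0$.

In the second case, neither $A$ nor $R^0$ has a component in $\h_1$ on $\cU$. Then the same holds for $R$, contrary to Proposition \ref{analytic}. So $\omega=0$ and $R^0=0$.
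\end{proof}

\noindent
Let $\alpha:\h\to TM$ be the adjoint of $A$, so that $\alpha(\xi_a)=\alpha^a$. For a $\nabla^0$-parallel section $\xi$ of $\h$, equation \eqref{ode} now reads
\begin{equation}\label{commute}
\nabla^0_v\,\alpha(\xi)=T^0\big(v,\alpha(\xi)\big)
\end{equation}
for all $v$, on all of $M$. Hence $\ker\alpha$ and its orthogonal complement $\fb=\im A$ are $\nabla^0$-parallel subbundles of $\h$.

\begin{lem}\label{orth}
If $v$ is the initial velocity of an admissible geodesic, then $\fb v\perp\cA$.
\end{lem}

\begin{proof}
Put $\mu(x)=\xi_b(v,x)\xi_b$. For $\xi\in\h$, let $p=\alpha(\xi)$ at the initial point, and let $y(t)=\alpha\big(\xi-t\mu(p)\big)$ along the geodesic. By \eqref{ode}, $\dot y=\alpha(\mu(y-p))$. So $y(t)=p$, first for small $t$ and then for all $t$. By compactness, $\alpha$ is uniformly injective on $\fb$. Therefore $\mu(p)\perp\fb$, which is the claim.
\end{proof}

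\begin{proof}[Proof of Theorem \ref{main}]
Trivialize $T\cU$ by $\nabla^0$-parallel fields $X_v$, $v\in V$, so that
\[
[X_v,X_w]=-T_0(v,w)-\xi_a(v,w)\,\alpha^a .
\]
Let $V_0$ be the space of all $v$ such that $v\perp\cA$ and $v\hk T_0=0$ throughout $\cU$. We show that $V_0$ has bounded codimension and is $\nabla$-parallel. We use twice the following observation:
\begin{itemize}
\item[$(*)$] If $v\perp\cA$ and $v\hk T_0\in\Lambda^2\cA$ throughout $\cU$, then $v\in V_0$.
\end{itemize}
Indeed, differentiating $\la\alpha^a,v\ra=0$ by means of \eqref{commute} shows that $v\hk T_0$ annihilates $\cA$.

By \eqref{commute}, the fields $\alpha^a$ commute with all $X_v$. Taking the Lie derivative of the bracket formula along $\alpha^b$, with $v,w$ far, shows that they commute with each other. Let $L$ be the local leaf space of $\cA$. The $X_v$ project to fields $\bar X_v$ on $L$. We give $L$ the metric whose dual is $\sum\bar X_{e_i}\otimes\bar X_{e_i}$; then $v\mapsto\bar X_v$ is isometric on $\cA^\perp$. Since $T_0$ is a $3$-form, all $\bar X_v$ are Killing fields.

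Let $D$ be the Levi-Civita connection of $L$. For $y$ parallel along a geodesic with velocity $x$, differentiate $\sum\la\bar X_{e_i},y\ra^2=|y|^2$ twice. The Jacobi equation gives
\[
\la R^L(y,x)x,y\ra=\sum_i\la D_x\bar X_{e_i},y\ra^2 .
\]
So the common kernel $\cN$ of the skew-symmetric maps $D\bar X_w$ lies in the nullity of $R^L$. We may assume that $\cN$ has constant rank. It is then parallel, because $D_x(D\bar X_w)=R^L(x,\bar X_w)$.

Suppose that $v\perp\cA$ and $v\hk T_0=0$ at one point. At this point $\bar X_v$ has length $|v|$, commutes with all $\bar X_w$, and is orthogonal to their brackets. By the Koszul formula for Killing fields, it lies in $\cN$ there. The $\cN$-component of $\bar X_v$ is parallel, and $|\bar X_v|\le|v|$ everywhere. Hence $\bar X_v$ is a parallel section of $\cN$ of length $|v|$. This means that $v\perp\cA$ and $[\bar X_v,\bar X_w]=0$ everywhere, so $v\in V_0$ by $(*)$. Thus $V_0$ has bounded codimension.

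Now let $v\in V_0$ and $\zeta\in\fb$. By Lemma \ref{orth}, $\zeta v\perp\cA$ throughout $\cU$. Proposition \ref{normal}(2) gives $\nabla^0_xT_0=-\frac12x\hk\Omega_0-A(x)\cdot T_0$. Differentiating $v\hk T_0=0$, we obtain
\[
T_0\big(A(x)v,y,z\big)=\tfrac12\,\Omega_0(x,v,y,z).
\]
The right side is alternating in $x,y,z$, and the left side vanishes for $x\perp\cA$. Hence $(\zeta v)\hk T_0\in\Lambda^2\cA$, and $\zeta v\in V_0$ by $(*)$.

Consequently, $V_0$ is parallel for $\nabla=\nabla^0+A$. By Proposition \ref{analytic}, $V_0^\perp$ is an $\h$-invariant subspace. It has bounded dimension, so it vanishes by (H). Then $A=0$, and $\nabla=\nabla^0$ is flat. This contradicts (H).
\end{proof}

\end{document}
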